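# Maximum Likelihood in Algebraic Conditional Density Models: a Finite Sample Wilks Inequality and Applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study maximum likelihood estimation in models whose conditional densities are polynomials of degree $p$ in $D$ real parameters. Such models are usually non convex and singular, and the general risk bounds available for them contain a factor $\log n$. We prove that this factor is never needed. Uniformly over the parameter set, the design and the true parameter, the maximized log-likelihood ratio and $n$ times the squared Hellinger risk are of order at most $D\log(2p)$. This worst-case order is exact. For a model contained in an algebraic variety, the bound is the dimension plus the logarithm of the degree. We deduce a penalized model selection theorem and a Kullback-Leibler risk bound. We then obtain two minimax rates up to absolute constants: $r(a+b)/n$ for $a\times b$ probability tables of rank $r$, and $(kq/n)\log(2+q\wedge\log n)$ for mixtures of $2\le k\le 2^{q/2}$ product distributions on $q$ bits when $n\ge(kq)^2$.

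## 1 Introduction

Let $(X_1,Y_1),\dots,(X_n,Y_n)$ be independent pairs, and let $s_0(\cdot|X_i)$ be the unknown density of $Y_i$ given $X_i$. We fit a model $S=\{s_\theta:\theta\in\Theta\subset\mathbb R^D\}$ in which each value $s_\theta(y|x)$ is a polynomial of degree at most $p$ in $\theta$. Latent class models, topic models, low rank contingency tables and discrete Bayesian networks with hidden nodes are all of this kind. We ask whether $D$ and $p$ alone control the likelihood ratio statistic and the risk of the maximum likelihood estimate, uniformly in $n$ and in $s_0$.

The classical answers are asymptotic and pointwise. Wilks [27] treated regular points, Chernoff [10] boundary points, and Drton [14] singular points of semi-algebraic models. Gassiat and van Handel [16] obtained local entropy bounds for finite location mixtures, with constants that depend on the true density.

General finite sample bounds lose a logarithm. The bracketing approach of Wong and Shen [28], extended to conditional densities by Cohen and Le Pennec [11], gives a risk of order $D\log n/n$ from a global entropy bound. It does better only when local brackets can be built for the model at hand. The $\rho$-estimators of Baraud, Birgé and Sart [3] reach $(V/n)\log(n/V)$ on classes of Vapnik-Chervonenkis dimension $V$, and here $V\lesssim D\log(2p)$ by Warren's theorem [25]. For general classes this logarithm is necessary, as histograms with free knots show [6]. It is absent in total variation [30], but that argument does not apply to the Hellinger loss or to the likelihood.

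The logarithm has so far been removed model by model. Mardia et al. [21] and Agrawal [1] bound the likelihood ratio of the full multinomial model. Doss et al. [13], Chen and Wu [9], Hundrieser and Manole [19] and Wang and Li [24] obtain sharp rates for Gaussian location mixtures. The closest work is that of Compton, Lugosi, Mourtada, Qian and Zhivotovskiy [12]. They reach the rate $M/n$ on the convex hull of $M$ arbitrary densities, which is a convex model of degree one, by means of new covering theorems. We have not seen the question posed for all polynomial models, and we know of no comparable general result even for degree two.

We answer it positively for every $D$ and $p$. Our starting point is the device on which the analysis of [11] rests: a candidate $s$ is replaced by its mixture $(1-\rho)s_0+\rho s$ with the truth. For $\rho\in(0,1)$, the likelihood of this mixture is controlled by a tensorized Hellinger distance, with no lower bound on the densities and no condition on the design. We let $\rho$ be a *complex* number. The control persists, and Cauchy's formula then shows that, on a Hellinger ball of squared radius $h/n$, the likelihood is essentially a polynomial in $s$ of degree $O(h)$ rather than $n$. The supremum of such a polynomial is bounded by linear algebra, so no brackets are needed.

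Latent structure models provide the main applications. For low rank tables we obtain the exact minimax rate in Hellinger and Kullback-Leibler losses. For mixtures of product distributions, the rate turns out to exceed the parameter count by an unbounded factor, which we determine for $n\ge(kq)^2$.

Section 2 deals with a single model. Its main result, Theorem 1, is stated in Section 2.4. Section 3 considers collections of models, and Section 4 treats the applications. All proofs are in the Appendix.

## 2 Single model maximum likelihood estimate

### 2.1 Framework and notation

The covariate $X_i$ has an arbitrary law $P_i$, possibly a point mass. A conditional density is a measurable function $s\ge0$ such that $\int s(y|x)\,d\lambda(y)=1$ for every $x$, where $\lambda$ is a fixed $\sigma$-finite measure. A model $S$ is a non empty set of conditional densities. Unless stated otherwise, $s_0$ need not belong to $S$.

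For two densities we put $d^2(f,g)=\int(\sqrt f-\sqrt g)^2d\lambda$ and $KL(f,g)=\int f\log(f/g)\,d\lambda$, so that $d^2\le KL$. As in [11], we average these losses over the design:
$$
d^{2\otimes n}(s,t)=\frac1n\sum_{i=1}^n\mathbb E\,d^2\big(s(\cdot|X_i),t(\cdot|X_i)\big),
$$
and similarly for $KL^{\otimes n}$. We also write
$$
H(s,t)=n\,d^{2\otimes n}(s,t),\qquad L(s)=\prod_{i=1}^n s(Y_i|X_i),\qquad \Lambda(s)=\log\frac{L(s)}{L(s_0)}.
$$
The sample has density $L(s_0)$ with respect to $\mu=\bigotimes_i(P_i\otimes\lambda)$. An $\eta$-maximizer is a measurable $\hat s\in S$ such that $\log L(\hat s)\ge\sup_S\log L-\eta$. The letters $c$ and $C$ denote positive absolute constants.

### 2.2 Asymptotic analysis of a polynomial model

Our basic structural condition is the following.

**Assumption (P$_{D,p}$).** We have $S=\{s_\theta:\theta\in\Theta\}$ for some set $\Theta\subset\mathbb R^D$, and $s_\theta(y|x)=P_{x,y}(\theta)/Q(\theta)$. Here $P_{x,y}$ and $Q$ are polynomials of degree at most $p$, with $p\ge1$. The polynomial $Q$ does not depend on $(x,y)$ and does not vanish on $\Theta$.

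The set $\Theta$ is arbitrary, the parametrization need not be identifiable, and the densities may vanish.

At a regular point, $2\sup_S\Lambda$ converges to a $\chi^2_D$ law. This says nothing about a true density that is close to a singularity, or that gives probability of order $1/n$ to some outcomes. A uniform bound is easy to get from the fact that the likelihood has degree $pn$. Indeed, Lemma 1 of the Appendix yields
$$
\mathbb P\Big(\sup_S\Lambda\ge x\Big)\le\binom{pn+D}{D}e^{-x}.\tag{1}
$$
This is an analogue of the method of types, and it leads to the rate $D\log n/n$. Our goal is to replace $n$ in (1) by a multiple of $x$.

### 2.3 Complex mixtures and Hilbert function

A mixture with a complex weight is no longer a density. Its total variation nevertheless exceeds one only by a multiple of the *squared* Hellinger distance.

**Proposition 1.** *For any densities $f,g$ and any $\rho\in\mathbb C$,*
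$$
\int|(1-\rho)f+\rho g|\,d\lambda\le1+2|\rho|(1+|\rho|)\,d^2(f,g).
$$

We now define the complexity of a model. Let $\mathcal P_j(S)$ be the real linear space of functions on $S$ spanned by the products
$$
s\mapsto s(y_1|x_1)\cdots s(y_l|x_l),\qquad 0\le l\le j.
$$
Its dimension $N_j(S)$ is the Hilbert function of $S$. It is non decreasing in $j$ and in $S$. For $\varepsilon\in(0,1/2]$, we put
$$
\mathfrak D_\varepsilon(S)=\sup_{j\ge0}\Big(\log N_j(S)-\frac{\varepsilon j}{40}\Big),\qquad \mathfrak D(S)=\mathfrak D_{1/2}(S).
$$
These non negative numbers depend neither on $n$, nor on the design, nor on $s_0$. All models below are assumed to have finite complexity.

**Proposition 2.** *Consider the two following cases.*

*(a) Assumption (P$_{D,p}$) holds. We then put $\Delta=1$.*

*(b) $S$ spans a finite dimensional space of functions, and lies in an irreducible variety of dimension $D$ and degree $\Delta$ in the complexification of that space. We then put $p=1$.*

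*In both cases,*
$$
\mathfrak D_\varepsilon(S)\le\log\Delta+D\log(1+40p/\varepsilon).
$$
*Moreover, $\mathfrak D_\varepsilon(S_1\cup\dots\cup S_K)\le\log K+\max_l\mathfrak D_\varepsilon(S_l)$ for any models $S_1,\dots,S_K$.*

In particular, (P$_{D,p}$) gives $\mathfrak D(S)\le D\log(1+80p)$. The complexity controls a localized form of Shtarkov's integral [22].

**Proposition 3.** *For every conditional density $s_*$ and every $h\ge0$,*
$$
\int\sup_{s\in S,\ H(s_*,s)\le h}L(s)\,d\mu\le3\,e^{\mathfrak D(S)+12h}.
$$

### 2.4 Single model maximum likelihood estimation

Our main result is the following inequality.

**Theorem 1.** *For every model $S$, every conditional density $s_0$, every design, every $n$ and every $\varepsilon\in(0,1/2]$,*
$$
\mathbb E\,\sup_{s\in S}\exp\Big((1-\varepsilon)\Lambda(s)+\frac\varepsilon4H(s_0,s)\Big)\le\frac{12}\varepsilon\,e^{\mathfrak D_\varepsilon(S)}.
$$

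It calibrates the likelihood ratio statistic for every sample size.

**Corollary 1.** *(i) In both cases of Proposition 2, for $x\ge2(D+1)$,*
$$
\mathbb P\Big(\sup_S\Lambda\ge x\Big)\le\Delta\Big(\frac{112\,p\,x}{D+1}\Big)^{D+1}e^{-x}.
$$
*(ii) Assume $s_0\in S$. Let $\alpha\in(0,1)$ and $x_\alpha=2\mathfrak D(S)+2\log(24/\alpha)$. With probability at least $1-\alpha$, the set*
$$
\{s\in S:\ \log L(s)\ge\textstyle\sup_S\log L-x_\alpha\}
$$
*contains $s_0$, and all its elements satisfy $d^{2\otimes n}(s_0,s)\le8x_\alpha/n$.*

The factor $e^{-x}$ is that of the chi-square limit. The bound in (i) has the same form as Agrawal's multinomial bound [1], with larger constants. Part (ii) gives a valid confidence set in singular models without the sample splitting of universal inference [26].

**Theorem 2.** *Every $\eta$-maximizer satisfies*
$$
\mathbb E\,d^{2\otimes n}(s_0,\hat s)\le4\inf_{s\in S}KL^{\otimes n}(s_0,s)+\frac{8\mathfrak D(S)+26+4\eta}{n}.
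$$
*If $s_0\in S$, then $H(s_0,\hat s)\le8(\mathfrak D(S)+t)+26+4\eta$ with probability at least $1-e^{-t}$.*

The dependence on the degree is not an artefact of the proof or of the estimator.

**Proposition 4.** *For all $D\ge2$ and $p\ge256$, there is a model without covariate that satisfies (P$_{D,p}$) and whose minimax squared Hellinger risk is at least $cD\log p/n$ for all large $n$.*

The maximum likelihood estimate may vanish on outcomes of positive probability, so its Kullback-Leibler risk may be infinite. Another estimator reaches the same rate in this stronger loss.

**Theorem 3.** *Assume there is no covariate. From $2n$ observations one can build a density $\tilde s$ such that, for every $s_0$,*
$$
\mathbb E\,KL(s_0,\tilde s)\le131\inf_{s\in S}KL(s_0,s)+800\,\frac{\mathfrak D(S)+1}{n}.
$$

We also obtain a local entropy bound.

**Corollary 2.** *Assume there is no covariate. If $s_1,\dots,s_K\in S$ lie in a Hellinger ball of radius $2\delta$ and have mutual distances larger than $\delta$, then $\log K\le C(\mathfrak D(S)+1)$.*

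For a convex hull of $M$ densities, $\mathfrak D(S)\le M\log81$. The last two statements thus extend the local entropy bound of [12], and their Kullback-Leibler rate taken in expectation, to all algebraic models. We do not extend their high probability Kullback-Leibler bounds.

## 3 Model selection and penalized maximum likelihood

### 3.1 Framework

The rank of a table or the number of latent classes is rarely known. We therefore consider a countable family of models $(S_m)_{m\in\mathcal M}$, with weights that satisfy the usual coding condition [4, 11].

**Assumption (K).** The numbers $x_m\ge0$ satisfy $\sum_me^{-x_m}\le\Sigma<\infty$.

Given a penalty, let $\hat m$ and $\hat s\in S_{\hat m}$ be measurable and such that
$$
\log L(\hat s)-\operatorname{pen}(\hat m)\ge\sup_m\sup_{s\in S_m}\big(\log L(s)-\operatorname{pen}(m)\big)-\eta.
$$

### 3.2 A general theorem for penalized estimation in algebraic models

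**Theorem 4.** *If Assumption (K) holds and $\operatorname{pen}(m)\ge2(\mathfrak D(S_m)+x_m)$ for all $m$, then*
$$
\mathbb E\,d^{2\otimes n}(s_0,\hat s)\le4\inf_m\Big(\inf_{s\in S_m}KL^{\otimes n}(s_0,s)+\frac{\operatorname{pen}(m)}n\Big)+\frac{8\log(24\Sigma)+4\eta}{n}.
$$

For models of bounded degree, the complexity part of the penalty is thus a constant multiple of the number of parameters.

As an illustration, the squared piecewise polynomial densities of [11] have degree $2$ in their coefficients. The term $2\log n$ that multiplies the dimension in the penalty used there can therefore be dropped, for every partition. In exchange, our leading constant is $4$, whereas [11] obtains a constant close to $1$ for a loss equivalent to $d^{2\otimes n}$.

## 4 Latent structure models

### 4.1 Polynomial parametrizations

The following models satisfy Assumption (P$_{D,p}$). The loss is always measured between laws of the observations.

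| Model | $D$ | $p$ |
|---|---|---|
| $a\times b$ tables of rank at most $r$, joint or conditional | $r(a+b)$ | $2$ |
| Random dot product graphs on $N$ vertices in dimension $r$ | $rN$ | $2$ |
| Quantum states of rank $r$ in dimension $N$, any non adaptive measurements | $2rN$ | $2$ |
| Mixtures of $k$ product distributions on $q$ bits | $k(q+1)$ | $q+1$ |
| Discrete Bayesian networks on $v$ nodes, some hidden | number of table entries | $v$ |
| Determinantal laws $\det(M_A)/\det(I+M)$ on $N$ items | $N(N+1)/2$ | $N$ |

Logistic regression and Gaussian mixtures are not covered, since their densities are not polynomial in the parameter.

For a model without covariate, $R^H_n$ and $R^{KL}_n$ denote the minimax risks for the losses $d^2$ and $KL$, over all estimators.

### 4.2 Low rank probability tables

Let $S_r$ be the set of probability distributions on $\{1,\dots,a\}\times\{1,\dots,b\}$ of rank at most $r$, where $a,b\ge2$ and $1\le r\le a\wedge b$. Jain and Orlitsky [20] gave an efficient algorithm for this model whose total variation error is optimal up to logarithmic factors.

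**Theorem 5.** *For $n\ge r(a+b)$,*
$$
c\,\frac{r(a+b)}n\le R_n^H\le R_n^{KL}\le C\,\frac{r(a+b)}n .
$$
*The maximum likelihood estimate has squared Hellinger risk at most $48\,r(a+b)/n$. The same statements hold for the non negative rank.*

No incoherence condition and no lower bound on the entries is required. The bound for the maximum likelihood estimate also holds for conditional tables, that is for topic models, under any design. If $r$ is unknown, Theorem 4 applies with $x_r=r$ and $\operatorname{pen}(r)=11\,r(a+b)$.

### 4.3 Mixtures of product distributions

We now consider the mixtures of $k$ product distributions on $\{-1,1\}^q$, known as latent class models in statistics and much studied in learning theory [15]. Counting parameters suggests the rate $kq/n$, while discretization gives the upper bound $kq\log n/n$ [4, 29]. Neither is the correct order in general.

**Theorem 6.** *For $2\le k\le2^{q/2}$ and $n\ge kq$,*
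$$
c\,\frac{kq}n\log\Big(2+q\wedge\log\frac n{kq}\Big)\le R_n^H\le R_n^{KL}\le C\,\frac{kq}n\log\big(2+q\wedge\log n\big).
$$
*The two bounds agree up to an absolute constant when $n\ge(kq)^2$. The maximum likelihood estimate has squared Hellinger risk at most $Ckq\log(2+q)/n$.*

In the range $n\ge(kq)^2$, maximum likelihood is therefore minimax as soon as $\log n$ exceeds a fixed positive power of $q$. The lower bound comes from classes of very small weight with many nearly orthogonal scores, a mechanism that goes back to Hartigan [18]. The upper bound combines Theorem 3 with a sample compression step in the spirit of Ashtiani et al. [2], which lowers the degree from $q$ to $O(\log n)$.

Two questions are left open by Theorem 6. Its bounds may differ when $n$ is barely larger than $kq$. We also do not know whether the maximum likelihood estimate itself attains the iterated logarithm. Finally, all our results concern global maximizers, and we make no claim about their computation.

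## A Proofs for Section 2 (Single model maximum likelihood estimate)

Finite complexity implies $N_1(S)<\infty$. Every evaluation $s(y|x)$ is then a fixed affine combination of finitely many of them. This identifies $S$ with a subset of a Euclidean space, in which convergence implies pointwise convergence. By Scheffé's lemma and dominated convergence, it also implies convergence for $d^{2\otimes n}$.

Every subset of $S$ thus has a countable dense subset. The suprema below are measurable and, by monotone convergence, it is enough to bound them over finite subsets.

### A.1 Proof of Proposition 1

Put $u=\sqrt f$ and $v=\sqrt g$. For every complex $\rho$,
$$
(1-\rho)u^2+\rho v^2=\big(u+\rho(v-u)\big)^2+\rho(1-\rho)(v-u)^2.
$$
Since $\int u(v-u)\,d\lambda=-d^2(f,g)/2$, we have
$$
\int|u+\rho(v-u)|^2d\lambda=1+(|\rho|^2-\operatorname{Re}\rho)\,d^2(f,g).
$$
We conclude by the triangle inequality, as $|\rho|^2-\operatorname{Re}\rho+|\rho||1-\rho|\le2|\rho|(1+|\rho|)$. ∎

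### A.2 Proof of Proposition 2

We first check that $N_j(S)\le\Delta\binom{pj+D}D$.

In case (a), the map $F\mapsto Q(\theta)^jF(s_\theta)$ is linear and injective. It sends $\mathcal P_j(S)$ into the restrictions to $\Theta$ of the polynomials of degree at most $pj$, which gives the bound.

In case (b), we use Chardin's theorem [8]: the Hilbert function of an irreducible projective variety of dimension $D$ and degree $\Delta$ is at most $\Delta\binom{j+D}D$. We apply it to the projective closure of our variety. Real polynomials that are linearly independent on $S$ remain independent over $\mathbb C$ on the variety, so the bound follows.

Next, $\binom{pj+D}Dt^{pj}(1-t)^D\le1$ for $t\in(0,1)$, because the left-hand side is a binomial probability. Take $t=e^{-\varepsilon/(40p)}$ and use $(1-e^{-x})^{-1}\le1+1/x$. This proves the bound on $\mathfrak D_\varepsilon$.

Finally, a function on a union is determined by its restrictions, so that $N_j(\bigcup_l S_l)\le\sum_lN_j(S_l)$. ∎

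### A.3 Proof of Proposition 3

We use a classical property of Fekete points. Its combination with a count of polynomials is familiar in approximation theory and convex geometry [5, 7].

**Lemma 1.** *Let $\mathcal V$ be a linear space of dimension $N$ of real functions on a finite set $B$. There are $s_1,\dots,s_N\in B$ such that $\max_B|F|\le\sum_{a=1}^N|F(s_a)|$ for all $F\in\mathcal V$.*

*Proof.* Fix a basis $F_1,\dots,F_N$ and choose points that maximize $|\det(F_i(s_a))|$. The maximum is positive. By Cramer's rule, $F(s)=\sum_a\gamma_a(s)F(s_a)$ for all $F\in\mathcal V$, where each $\gamma_a(s)$ is a ratio of two such determinants. Hence $|\gamma_a(s)|\le1$. ∎

Applied to $\mathcal P_n(S)$, this lemma gives $\int\sup_SL\,d\mu\le N_n(S)$, and (1) follows by Markov's inequality.

To localize, fix a conditional density $s_*$ and expand the likelihood of the mixture:
$$
\prod_{i=1}^n\big((1-\rho)s_*+\rho s\big)(Y_i|X_i)=\sum_{j\ge0}\rho^je_j(s),\tag{2}
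$$
with $e_j=0$ for $j>n$. Taking $\rho=1$ gives $L(s)=\sum_je_j(s)$. For fixed observations, $s\mapsto e_j(s)$ belongs to $\mathcal P_j(S)$. We bound these coefficients by Cauchy's formula. Han and Niles-Weed [17] use estimates of this kind for elementary symmetric polynomials in another problem.

**Lemma 2.** *Let $B$ be a finite subset of $\{s\in S:H(s_*,s)\le h\}$. For $s\in B$ and $j\ge0$,*
$$
\int|e_j(s)|\,d\mu\le2^{-j}e^{12h},\qquad\int\max_B|e_j|\,d\mu\le N_j(S)\,2^{-j}e^{12h}.
$$

*Proof.* Let $|\rho|=2$. By Proposition 1 and the product form of $\mu$, the modulus of (2) has $\mu$-integral at most
$$
\prod_{i=1}^n\Big(1+12\,\mathbb E\,d^2\big(s_*(\cdot|X_i),s(\cdot|X_i)\big)\Big)\le e^{12h}.
$$
By Cauchy's formula, $|e_j(s)|$ is at most $2^{-j}$ times the average of this modulus over the circle $|\rho|=2$. Fubini's theorem gives the first bound.

For the second bound, apply Lemma 1 to the restrictions to $B$ of the elements of $\mathcal P_j(S)$. This space does not depend on the observations, so the points $s_a$ do not either. Summing the first bound over them concludes the proof. ∎

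Put $\zeta=e^{1/80}/2<0.51$. Since $N_j(S)2^{-j}\le e^{\mathfrak D(S)}\zeta^j$, summing over $j$ gives
$$
\int\max_BL\,d\mu\le\frac{e^{\mathfrak D(S)+12h}}{1-\zeta}\le3\,e^{\mathfrak D(S)+12h}.\qquad∎
$$

### A.4 Proof of Theorem 1

Write $A=e^{\mathfrak D_\varepsilon(S)}\ge1$ and $N_j=N_j(S)$. Then $N_j\le Ae^{\varepsilon j/40}$, and in particular $N_j2^{-j}\le A\zeta^j$.

Fix an integer $h\ge0$ and a finite subset $B$ of the shell $\{s\in S:h\le H(s_0,s)<h+1\}$. We use (2) with $s_*=s_0$, and we set
$$
J=20(h+1),\qquad R(s)=\sum_{j>J}e_j(s).
$$

**Reduction to a few points.** For fixed observations, $L-R$ belongs to $\mathcal P_J(S)$. Lemma 1 provides non random points $s_1,\dots,s_N\in B$, with $N\le N_J$, such that $\max_B|L-R|\le\sum_a|L(s_a)-R(s_a)|$. Hence
$$
\max_BL\le\sum_{a=1}^NL(s_a)+W,\qquad W=\sum_{a=1}^N|R(s_a)|+\max_B|R|.\tag{3}
$$

**The remainder.** We apply both parts of Lemma 2 and use $N\le N_j$ for $j>J$. This gives
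$$
\int W\,d\mu\le2e^{12(h+1)}\sum_{j>J}N_j2^{-j}\le\frac{2\zeta}{1-\zeta}\,A\,\big(e^{12}\zeta^{20}\big)^{h+1}\le Ae^{-h}.
$$
The last step uses $e^{12}\zeta^{20}<e^{-1.6}$ and $2\zeta/(1-\zeta)<2.1$. By Jensen's inequality,
$$
\mathbb E\big(W/L(s_0)\big)^{1-\varepsilon}\le(Ae^{-h})^{1-\varepsilon}\le Ae^{-\varepsilon h/2}.\tag{4}
$$

**The main term.** The weighted arithmetic-geometric mean inequality gives $s^{1-\varepsilon}s_0^\varepsilon\le(1-2\varepsilon)s+2\varepsilon\sqrt{ss_0}$. For each $x$, the right-hand side has integral $1-\varepsilon d^2(s_0(\cdot|x),s(\cdot|x))$. By independence,
$$
\mathbb E\,e^{(1-\varepsilon)\Lambda(s)}\le e^{-\varepsilon H(s_0,s)}\le e^{-\varepsilon h}\qquad\text{for }s\in B.
$$
Since $N\le Ae^{\varepsilon(h+1)/2}$, we get
$$
\sum_{a=1}^N\mathbb E\,e^{(1-\varepsilon)\Lambda(s_a)}\le e^{1/4}Ae^{-\varepsilon h/2}.\tag{5}
$$

**Summation over the shells.** Divide (3) by $L(s_0)$ and use the subadditivity of $x\mapsto x^{1-\varepsilon}$. By (4) and (5),
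$$
\mathbb E\max_Be^{(1-\varepsilon)\Lambda}\le(1+e^{1/4})\,Ae^{-\varepsilon h/2}.
$$
This bound extends to the whole shell, on which $e^{\varepsilon H/4}\le e^{1/8}e^{\varepsilon h/4}$. The expectation in Theorem 1 is therefore at most
$$
e^{1/8}(1+e^{1/4})A\sum_{h\ge0}e^{-\varepsilon h/4}\le2.6\,A\Big(1+\frac4\varepsilon\Big)\le\frac{12A}\varepsilon.\qquad∎
$$

### A.5 Proofs of Corollary 1 and Theorem 2

For Corollary 1(i), Markov's inequality and Proposition 2 bound the probability by
$$
\Delta\,(41p/\varepsilon)^{D+1}e^{-(1-\varepsilon)x}.
$$
We take $\varepsilon=(D+1)/x$ and note that $41e<112$.

For the other statements, let
$$
Z=\sup_{s\in S}\Big(\frac{\Lambda(s)}2+\frac{H(s_0,s)}8\Big).
$$
Theorem 1 with $\varepsilon=1/2$ gives $\mathbb Ee^Z\le24e^{\mathfrak D(S)}$. Hence
$$
\mathbb EZ\le\mathfrak D(S)+\log24,\qquad\mathbb P\big(Z\ge\mathfrak D(S)+\log24+t\big)\le e^{-t}.\tag{6}
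$$

With probability at least $1-\alpha$ we have $Z\le x_\alpha/2$. On this event $\sup_S\Lambda\le x_\alpha$, so $s_0$ belongs to the set of Corollary 1(ii). Every element $s$ of that set has $\Lambda(s)\ge-x_\alpha$, whence $H(s_0,s)\le8Z-4\Lambda(s)\le8x_\alpha$.

Finally, let $s\in S$ have finite $KL^{\otimes n}(s_0,s)$. Since $\Lambda(\hat s)\ge\Lambda(s)-\eta$,
$$
H(s_0,\hat s)\le8Z-4\Lambda(s)+4\eta.
$$
The first part of Theorem 2 follows from (6), from $\mathbb E\Lambda(s)=-nKL^{\otimes n}(s_0,s)$ and from $8\log24<26$. The second part follows by taking $s=s_0$. ∎

### A.6 Proofs of Theorem 3 and Corollary 2

*Proof of Theorem 3.* We localize with the first half of the sample. On the second half we turn a coding bound into a risk bound by averaging predictive densities, as in Yang and Barron [29]. Write $\mathfrak D=\mathfrak D(S)$.

Let $s_*$ be a $1$-maximizer computed from the first $n$ observations and chosen in a fixed countable dense subset of $S$. On the space of the last $n$ observations, define
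$$
g=\sum_{h\ge1}\frac{2^{-h}}{3e^{\mathfrak D+12h}}\ \sup_{s\in S,\ H(s_*,s)\le h}L(s).
$$
By Proposition 3, $0<\int g\,d\mu\le1$. The normalized density $\bar g$ thus satisfies $\bar g\ge g$. For $s\in S$, keeping only the term $h=\lfloor H(s_*,s)\rfloor+1$ gives
$$
L(s)\le\bar g\,\exp\big(\mathfrak D+15+13H(s_*,s)\big).
$$
Consequently,
$$
KL(s_0^{\otimes n},\bar g)\le nKL(s_0,s)+\mathfrak D+15+13\,n\,d^2(s_*,s).
$$

Let $\tilde s$ be the average of the $n$ successive predictive densities of $\bar g$ along the second half of the sample. By the chain rule and convexity,
$$
\mathbb E[KL(s_0,\tilde s)\mid s_*]\le KL(s_0^{\otimes n},\bar g)/n.
$$
By Theorem 2,
$$
\mathbb E\,d^2(s_*,s)\le2\,\mathbb E\,d^2(s_0,s_*)+2KL(s_0,s)\le10\,KL(s_0,s)+\frac{16\mathfrak D+60}n.
$$
Together these bounds give $\mathbb E\,KL(s_0,\tilde s)\le131\,KL(s_0,s)+(209\mathfrak D+795)/n$. ∎

*Proof of Corollary 2.* We may assume $K\ge2$, so that $\delta^2<2$. Choose $n$ with $8\mathfrak D+31\le n\delta^2\le8\mathfrak D+33$, and let $\hat s$ maximize the likelihood over $\{s_1,\dots,s_K\}$.

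Under $s_a$, we apply (6) with $t=\log2$. With probability at least $1/2$ we have $H(s_a,\hat s)<8\mathfrak D+31$, which forces $\hat s=s_a$. By Proposition 3,
$$
\frac K2\le\sum_a\int_{\{\hat s=s_a\}}L(s_a)\,d\mu\le\int\max_aL(s_a)\,d\mu\le3e^{\mathfrak D+48n\delta^2}.\qquad∎
$$

### A.7 Proof of Proposition 4

The next lemma is also used for Theorem 6.

**Lemma 3.** *Let $v_1,\dots,v_K$, with $K\ge256$, be functions on a probability space $(\Omega,\nu)$ such that*
$$
\int v_a\,d\nu=0,\quad\|v_a\|_2=1,\quad v_a\ge-1,\quad\|v_a\|_3^3\le G,\quad\|v_a-v_{a'}\|_2^2\ge\tfrac12\ \ (a\ne a').
$$
*Let $B\ge1$ be an integer and $\tau^2=B\log K/(16n)$, and assume that $\tau G\le1/32$. Give $\{1,\dots,B\}\times\Omega$ the product of the uniform law and $\nu$. Then the densities*
$$
f_\sigma(l,\omega)=1+\tau v_{\sigma_l}(\omega),\qquad\sigma\in\{1,\dots,K\}^B,
$$
*have minimax squared Hellinger risk at least $\tau^2/384$.*

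*Proof.* Since $G\ge1$, these functions are positive. Let $f=1+\tau v_a$ and $f'=1+\tau v_{a'}$ with $a\neq a'$, and put $I=\int(f-f')^2d\nu\ge\tau^2/2$. By Hölder's inequality,
$$
\int(f-f')^2(f+f')\,d\nu\le2I+8\tau^3G\le3I.
$$
The Cauchy-Schwarz inequality then gives $\int(f-f')^2/(f+f')\,d\nu\ge I/3$. Hence $d^2(f,f')\ge I/6\ge\tau^2/12$.

A Hamming ball of radius $B/2$ contains at most $2^BK^{B/2}$ words. A greedy choice thus yields at least $K^{B/4}$ words at mutual distance at least $B/2$. The corresponding densities satisfy $d^2(f_\sigma,f_{\sigma'})\ge\tau^2/24$, and $KL(f_\sigma,1)\le\tau^2$.

By Fano's inequality [23], any test between them has average error probability at least
$$
1-\frac{n\tau^2+\log2}{(B/4)\log K}\ge\frac14.
$$
Apply this to the test that selects the density nearest to a given estimator. An error implies a loss of at least $\tau^2/96$. ∎

For Proposition 4, take $K=p$, $B=D-1$, the uniform law on $\Omega=\{1,\dots,p\}$, and
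$$
v_a(\omega)=\frac{p\,\mathbf 1_{\{\omega=a\}}-1}{\sqrt{p-1}}.
$$
Let $\Pi_\omega$ be the polynomial of degree at most $p-1$ such that $\Pi_\omega(a)=v_a(\omega)$ for $a=1,\dots,p$. The densities $1+\tau\Pi_\omega(t_l)$, with parameter $(\tau,t)\in[0,1]\times\{1,\dots,p\}^{D-1}$, form a model that satisfies (P$_{D,p}$). Lemma 3 applies to it for all large $n$. ∎

## B Proof for Section 3 (Model selection and penalized maximum likelihood)

Let
$$
Z'=\sup_m\sup_{s\in S_m}\Big(\frac{\Lambda(s)-\operatorname{pen}(m)}2+\frac{H(s_0,s)}8\Big).
$$
Theorem 1 and Assumption (K) give
$$
\mathbb Ee^{Z'}\le\sum_m24\,e^{\mathfrak D(S_m)-\operatorname{pen}(m)/2}\le24\Sigma.
$$
For any $m$ and any $s\in S_m$ with finite $KL^{\otimes n}(s_0,s)$, the definition of $\hat s$ implies
$$
H(s_0,\hat s)\le8Z'-4\Lambda(s)+4\operatorname{pen}(m)+4\eta.
$$
We take expectations and use $\mathbb EZ'\le\log(24\Sigma)$. This proves Theorem 4. ∎

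## C Proofs for Section 4 (Latent structure models)

### C.1 Proof of Theorem 5

A table of rank at most $r$ is the product of an $a\times r$ matrix and an $r\times b$ matrix. Proposition 2 thus gives $\mathfrak D(S_r)\le r(a+b)\log161\le5.1\,r(a+b)$. The upper bounds follow from Theorems 2 and 3, since $r(a+b)\ge4$.

For the lower bound, assume $a\ge b$. Every distribution supported on the first $r$ columns has non negative rank at most $r$. The model therefore contains the full multinomial model on $K=ra\ge r(a+b)/2$ cells. For $n\ge K\ge2$, the minimax squared Hellinger risk of that model is at least $cK/n$. This classical bound follows from Assouad's lemma [23], applied to paired perturbations of the uniform law. ∎

### C.2 Proof of the upper bounds of Theorem 6

The model satisfies (P$_{k(q+1),\,q+1}$). Theorems 2 and 3 give the bound $Ckq\log(2+q)/n$, both for the maximum likelihood estimate and for $R_n^{KL}$. This suffices unless $\log n$ is smaller than $q$.

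After a change of notation, we may therefore assume that we have $3n$ observations, with $n\ge2$ and $T:=\lceil\log n\rceil\le q$. We must reach the risk $Ckq\log(2T)/n$. The first $n$ observations are used to build a model $S^*$ of low degree. Theorem 3 is then applied to $S^*$ with the remaining $2n$ observations.

**The model.** Let $m=\lceil q/T\rceil\le2q/T$. For $A\subset\{1,\dots,n\}$ with $|A|\le m$, let $\pi_A$ be the product distribution whose marginals are the add-one estimates computed from $(Y_i)_{i\in A}$. It has full support. There are at most $(n+1)^m\le e^{4q}$ such sets $A$.

For a product distribution $\pi$ of full support, let $\chi_i$ be the $i$th coordinate, centred and normalized under $\pi$. The products $\chi_I=\prod_{i\in I}\chi_i$ are orthonormal in $L^2(\pi)$. For $t\in\mathbb R^q$, put
$$
G_{\pi,t}=\sum_{|I|\le7T}\chi_I\prod_{i\in I}t_i .
$$
Let $U$ be the uniform law. We define $S^*$ as the set of all probability distributions of the form
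$$
(1-n^{-2})\sum_{l=1}^k\gamma_l\,\pi_{A_l}\,G_{\pi_{A_l},t_l}^2+n^{-2}U,\qquad\gamma_l\ge0,\ t_l\in\mathbb R^q .
$$
It is a union of at most $e^{4kq}$ models satisfying (P$_{k(q+1),\,14T+1}$). By Proposition 2,
$$
\mathfrak D(S^*)\le Ckq\log(2T).\tag{7}
$$

**Approximation of one class.** Let $\nu$ be a product distribution with $KL(\nu,\pi)\le2T$. We can write
$$
\sqrt{\nu/\pi}=\prod_i(\alpha_i+\beta_i\chi_i),\qquad\alpha_i>0,\quad\alpha_i^2+\beta_i^2=1.
$$
The product $\prod_i\alpha_i$ is the Hellinger affinity of $\nu$ and $\pi$. It is at least $e^{-KL(\nu,\pi)/2}$ by Jensen's inequality. Hence $\sum_i\beta_i^2\le-\sum_i\log\alpha_i^2\le2T$.

In the expansion of $\sqrt{\nu/\pi}$ on the $\chi_I$, the terms with $|I|>7T$ have total squared norm $\mathbb P(\sum_i\xi_i>7T)$, where the $\xi_i$ are independent Bernoulli variables with means $\beta_i^2$. By Chernoff's bound, this is at most $e^{-7T+2(e-1)T}\le n^{-3}$.

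The other terms sum to a positive multiple of $G_{\pi,t}$, with $t_i=\beta_i/\alpha_i$. The distribution $\nu'$ proportional to $\pi G_{\pi,t}^2$ thus has affinity at least $1-n^{-3}$ with $\nu$.

Let $\nu''=(1-n^{-2})\nu'+n^{-2}U$. Then $d^2(\nu,\nu'')\le4n^{-2}$ by convexity, and $\nu/\nu''\le n^22^q$. We use the inequality $KL(f,g)\le(2+\log\|f/g\|_\infty)\,d^2(f,g)$ from [11, Proposition 1]. As $T\le q$, it gives
$$
KL(\nu,\nu'')\le20q/n^2.
$$

If instead $KL(\nu,\pi)>2T$, we take $t=0$, that is $\nu'=\pi$. Then $KL(\nu,\nu'')\le KL(\nu,\pi)+2n^{-2}$.

**Approximation of the mixture.** Let $s_0=\sum_lw_l\nu_l$ and $K_l=\min_AKL(\nu_l,\pi_A)$. Build $\nu_l''$ from a set $A_l$ that attains this minimum. Then $\sum_lw_l\nu_l''$ belongs to $S^*$. By joint convexity,
$$
\inf_{s\in S^*}KL(s_0,s)\le\frac{20q}{n^2}+\sum_lw_lK_l\mathbf 1_{\{K_l>2T\}}.\tag{8}
$$

A binomial variable $V$ with parameters $(j,w)$, $w>0$, satisfies
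$$
\mathbb E\frac1{V+1}\le\frac1{(j+1)w}.\tag{9}
$$
It follows that the add-one estimate of a Bernoulli law from $j$ observations has expected chi-square divergence at most $1/(j+1)$. The same bound holds for the Kullback-Leibler divergence. If $A$ consists of $j$ draws from $\nu_l$, we therefore have $\mathbb E\,KL(\nu_l,\pi_A)\le q/(j+1)$.

Condition on the latent labels, and let $n_l$ be the number of labels equal to $l$ among the first $n$. If $n_l<m$, we use all these observations, and $K_l$ has conditional mean at most $q/(n_l+1)$.

Otherwise, we form $g=\lfloor n_l/m\rfloor$ disjoint groups of size $m$. Their divergences are independent, with mean at most $q/(m+1)\le T$. Each exceeds $2T$ with probability at most $1/2$. We bound $K_l$ by the first divergence, and the indicator in (8) by the event that all the others exceed $2T$. The conditional mean of $K_l\mathbf 1_{\{K_l>2T\}}$ is then at most
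$$
\frac q{m+1}\,2^{1-g}\le\frac{2q}{(m+1)(g+1)}\le\frac{2q}{n_l+1}.
$$

Applying (9) to $n_l$, we see that each term of the sum in (8) has mean at most $2q/n$. Thus $\mathbb E\inf_{S^*}KL(s_0,\cdot)\le22kq/n$. Theorem 3, applied conditionally on the first $n$ observations, and (7) complete the proof. ∎

### C.3 Proof of the lower bound of Theorem 6

Put $w=q\wedge\log(n/(kq))$, and assume first that $w\ge w_0:=12\cdot300^2$. Let $u=w/12$.

Let $B$ be the largest power of two not exceeding $k/2$, so that $B>k/4$. The first $\log_2B$ bits encode a block index $l\in\{1,\dots,B\}$. The remaining $q'\ge q/2$ bits form the space $\Omega$, with its uniform law. Put $t=\sqrt{u/q'}\le1/2$. For $\delta\in[t/2,t]^{q'}$, define the product density
$$
\varphi_\delta(\omega)=\prod_{i=1}^{q'}(1+\delta_i\omega_i).
$$

**Moments and correlations.** We have
$$
\|\varphi_\delta\|_2^2=\prod_i(1+\delta_i^2)\ge1+\frac u4\ge2,\qquad\|\varphi_\delta\|_3^3=\prod_i(1+3\delta_i^2)\le e^{3u}.
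$$
Moreover,
$$
\frac{\langle\varphi_\delta,\varphi_{\delta'}\rangle^2}{\|\varphi_\delta\|_2^2\,\|\varphi_{\delta'}\|_2^2}=\prod_i\Big(1-\frac{(\delta_i-\delta_i')^2}{(1+\delta_i^2)(1+\delta_i'^2)}\Big)\le e^{-|\delta-\delta'|^2/2}.
$$

Let $v_\delta=(\varphi_\delta-1)/\|\varphi_\delta-1\|_2$. Since $\|\varphi_\delta-1\|_2^2\ge\|\varphi_\delta\|_2^2/2\ge1$, we have $v_\delta\ge-1$ and $\|v_\delta\|_3^3\le G:=2e^{3u}$. If $|\delta-\delta'|\ge2$, then $\langle v_\delta,v_{\delta'}\rangle\le2/e<3/4$, and so $\|v_\delta-v_{\delta'}\|_2^2\ge1/2$.

**Packing.** A Euclidean ball of radius $2$ in $\mathbb R^{q'}$ has volume at most $(8\pi e/q')^{q'/2}$. A maximal $2$-separated subset of $[t/2,t]^{q'}$ therefore has at least
$$
\big(u/(32\pi e)\big)^{q'/2}\ge u^{q'/4}
$$
points. We keep $K=\lceil u^{q'/4}\rceil$ of them, so that $(q/8)\log u\le\log K\le q\log u$.

The number $\tau$ of Lemma 3 then satisfies $\tau^2\le(kq/n)\log u\le e^{-12u}\log u$. In particular, $\tau G\le1/32$.

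**Conclusion.** On each block, the density $1+\tau v_\delta$ is a convex combination of the uniform density and $\varphi_\delta$. The densities $f_\sigma$ of Lemma 3 are thus mixtures of $2B\le k$ product distributions on $\{-1,1\}^q$. That lemma gives
$$
R_n^H\ge\frac{\tau^2}{384}\ge c\,\frac{kq}n\log(2+w).
$$

It remains to treat $w<w_0$, where the claim is $R_n^H\ge ckq/n$.

- If $q\ge w_0$, we use that $R_n^H$ is non increasing in $n$. The previous case, at the sample size $\lceil kqe^{w_0}\rceil\ge n$, bounds $R_n^H$ below by an absolute constant. This suffices because $kq/n\le1$.
- If $q<w_0$, then $kq$ is bounded. The two point bound $c/n$ for a single Bernoulli parameter suffices. ∎
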